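\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf The incipient infinite cluster of the contact process and of oriented percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
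\maketitle

\begin{abstract}
Consider the critical contact process, or critical oriented percolation, on $\Z^d$, started from one site. We prove that for every $d\ge1$ the law of the process conditioned to survive until time $t$ converges as $t\to\infty$. The limit is the incipient infinite cluster. Its known constructions for oriented models use the lace expansion and need $d>4$.

We also show that the limit does not depend on how it is taken. The same measure is obtained by conditioning on any rare, increasing, translation invariant property of the cluster, by conditioning a slightly supercritical process to live forever, by size-biasing and, for symmetric models, by conditioning on hitting an arbitrary distant set.

Most of the results hold for contact processes on countable groups. In particular, at the critical point there is exactly one homogeneous eigenmeasure with eigenvalue zero, up to a constant. When the dual process dies out, as it does on $\Z^d$, this measure is the limit of the process seen from a typical infected site. This answers a question of Swart in the critical case.
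\end{abstract}
\tableofcontents

\medskip
\noindent{\bf AMS Subject Classifications (2020)}: Primary 60K35; Secondary 82B43, 60J45

\medskip
\noindent{\bf Keywords and Phrases}: contact process, oriented percolation, incipient infinite cluster, growth bound, harmonic function, $h$-transform, ratio limit theorem, eigenmeasure.

\section{Introduction}
\subsection{Model}

Let $\Lambda$ be a countable group with unit $o$, and let $\cP$ be the set of its finite subsets. The main case is $\Lambda=\Z^d$, which we write additively. We treat two models together.
\begin{description}
\item{(C)} {\it The contact process.} The time set is $\T=[0,\infty)$. We are given $\delta>0$ and a summable function $a\ge0$ on $\Lambda\setminus\{o\}$. Each site $x$ carries independent Poisson processes of recovery marks, at rate $\delta$, and of arrows from $x$ to $xv$, at rate $a(v)$. An open path moves forward in time, may follow arrows, and avoids recovery marks. Put $D=\{o\}\cup\{v:a(v)>0\}$.
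\item{(O)} {\it Oriented percolation.} Here $\Lambda=\Z^d$ and $\T=\{0,1,2,\dots\}$. We are given $p\in(0,1)$ and a finite set $D\subset\Z^d$ containing $o$. The bonds $(x,n)\to(x+v,n+1)$, $v\in D$, are open independently with probability $p$.
\end{description}
We call $\delta$, respectively $p$, the {\it parameter}. The {\it marks} of a site are its recovery marks and outgoing arrows, or the states of its outgoing bonds. Let $\cF_t$ be the $\sigma$-field generated by the marks in the time interval $[0,t]$. An event is {\it local} if it depends only on the marks of finitely many sites in a bounded time interval. We write $\mu_j\Rightarrow\mu$ if $\mu_j(E)\to\mu(E)$ for every local event $E$.

Let $\xi^A_{s,t}$ be the set of $y$ such that an open path leads from $A\times\{s\}$ to $(y,t)$. We write $\xi^A_t=\xi^A_{0,t}$ and $\xi_t=\xi^o_t$, dropping the braces around singletons. The process is additive: $\xi^{A\cup B}_t=\xi^A_t\cup\xi^B_t$. The {\it cluster} and its {\it lifetime} are
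$$
\cC=\{(x,t):x\in\xi_t\},\qquad \tau=\inf\{t:\xi_t=\emptyset\}.
$$
The process {\it dies out} if $\P(\tau<\infty)=1$. For $A\in\cP$ put
$$
P_tf(A)=\E f(\xi^A_t),\qquad \pi_t(A)=\P(\xi^A_t\ne\emptyset),\qquad m_t(A)=\E|\xi^A_t|,
$$
and let $\pi_t=\pi_t(o)$, $m_t=m_t(o)$. By additivity, $\pi_t(A)\le|A|\pi_t$ and $m_t(A)\le|A|m_t$.

We always suppose that any two sites lie in a common set of the form $xD^n$. On $\Z^d$ this says that $D$ generates the group. By induction every finite set lies in some $xD^n$, and so
\begin{equation}\label{irr}
\mbox{for each nonempty $A\in\cP$ there are $x$ and $n$ with }\ \P(\xi_n=x^{-1}A)>0.
\end{equation}

\subsection{Motivation}

A critical process on $\Z^d$ dies out, but it lives for a long time with a probability that decays only slowly. The {\it incipient infinite cluster} (IIC) is meant to describe the process on this rare event. The basic problem is to show that $\P(\,\cdot\mid\xi_t\ne\emptyset)$ has a limit, and that other natural ways of making the cluster large give the same limit. The purpose of this paper is to solve this problem in all dimensions.

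One preliminary step, Lemma \ref{l:div}, uses a second moment argument like that of Engl\"ander, Ren and Song \cite{ERS} for superdiffusions. There the total mass is governed by the $L^\infty$-growth bound $\lambda_\infty$ of the mean semigroup. A positive eigenfunction with eigenvalue $\lambda_\infty$ gives a martingale, and the second moment of this martingale controls survival. In the borderline case $\lambda_\infty=0$ the outcome depends on whether a Green potential diverges.

In our setting $\lambda_\infty=0$ at the critical point. The second moment of the corresponding martingale grows at most linearly, and this forces the Green potential $\sum_n\pi_n$ to diverge. The main new step is to deduce from this divergence that the harmonic function is {\it unique}. The IIC is its $h$-transform.

\subsection{Known results}

Kesten \cite{Kesten} constructed the IIC of unoriented planar percolation in two ways. He conditioned the critical cluster to leave a large box, and he conditioned a slightly supercritical cluster to be infinite. Basu and Sapozhnikov \cite{BS} extended his method to graphs on which crossing probabilities are quasi-multiplicative.

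For oriented percolation, van der Hofstad, den Hollander and Slade \cite{HHS02} constructed the IIC as the limit of the measures biased by $|\xi_n|$. Their proof uses the lace expansion and applies to sufficiently spread-out models with $d>4$. They showed that conditioning on survival gives the same limit if $n\pi_n$ converges to a positive constant, and they proved this convergence in \cite{HHS07}. For related results on the high-dimensional contact process see \cite{HS,HH}. When $d=1$, planar methods give an invariant measure for the critical process seen from its edge \cite{CDS} and a box-crossing property \cite{DTT}. We know of no construction of the IIC for $d=2,3,4$, nor of one that covers all finite range models in any given dimension $d>4$.

Swart \cite{Swart09} studied contact processes on groups through their {\it eigenmeasures}, which are dual to eigenfunctions of $P_t$. He proved that a homogeneous eigenmeasure with eigenvalue $\lambda_\infty$ exists. His first open problem \cite[Section 1.5]{Swart09} asks for a proof that it is unique, and that it is the long-time limit of the process started from one site distributed according to counting measure. He proved uniqueness when $\lambda_\infty=0$ and the upper invariant measure is nontrivial. Sturm and Swart \cite{SS} solved the problem when $\lambda_\infty<0$. Neither result covers a critical process that dies out.

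For critical Galton--Watson trees, many different conditionings are known to have the same local limit; see Abraham and Delmas \cite{AD} and, for general monotone functionals, He \cite{He}. Theorem \ref{th2} below is an analogue of these results for models without the branching property.

\subsection{Our main results}

The number $m_t$ is the norm on $\ell^\infty(\Lambda)$ of the kernel $\P(y\in\xi^x_t)$. It is locally bounded in $t$ and satisfies $m_{s+t}\le m_sm_t$.

\begin{definition}[$L^\infty$-growth bound]\rm
Define
$$
\lambda_\infty:=\lim_{t\to\infty}\frac1t\log m_t=\inf_{t>0}\frac1t\log m_t.
$$
\end{definition}

\begin{assumption}\label{ass}\rm
From now on $\lambda_\infty=0$. Thus $1\le m_t=e^{o(t)}$.
\end{assumption}

\begin{remark}[The critical point]\label{r:crit}\rm
Assumption \ref{ass} holds when the parameter equals the threshold for survival. In model (C), \cite[Theorem 1.2]{Swart09} states that $\lambda_\infty$ is continuous in $\delta$, that survival implies $\lambda_\infty\ge0$, and that $\lambda_\infty>0$ implies survival. In model (O), $m_n$ grows at most polynomially. If $m_n<1$ held at $p_c$ for some $n$, it would hold for some $p>p_c$ as well, and that process would die out.

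Some of our theorems assume in addition that the process dies out. At the critical point this is known for the nearest neighbour contact process on $\Z^d$ \cite{BG90} and for oriented percolation \cite{GH}. See \cite{BG94} for finite range models and \cite[Corollary 1.3]{Swart09} for nonamenable groups.
\end{remark}

All functions on $\cP$ below are nonnegative and vanish at $\emptyset$. Such a function $f$ is {\it harmonic} if $P_tf=f$ for all $t\in\T$. It is {\it homogeneous} if $f(xA)=f(A)$ for all $x$ and $A$, and {\it increasing} if $A\subset B$ implies $f(A)\le f(B)$. Put $S_n=\sum_{j=0}^n\pi_j$.

\begin{theorem}[Existence of the IIC]\label{th1}\mbox{}
\begin{description}
\item{(1)} There is exactly one increasing homogeneous harmonic function $h$ with $h(o)=1$. For all $A\in\cP$ and $s\in\T$,
\begin{equation}\label{ratio}
\lim_{t\to\infty}\frac{\pi_{t+s}(A)}{\pi_t}=h(A).
\end{equation}
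\item{(2)} Let $\Q$ be the probability measure with $\Q(E)=\E[h(\xi_t);E]$ for $E\in\cF_t$. Then $\P(\,\cdot\mid\xi_t\ne\emptyset)\Rightarrow\Q$ as $t\to\infty$. More precisely, for integers $k,n\ge0$ and $t\ge k+n$,
\begin{equation}\label{rate}
\sup_{E\in\cF_k}\big|\P(E\mid\xi_t\ne\emptyset)-\Q(E)\big|\le\frac{S_k}{S_n},
\end{equation}
and $S_n\ge c\log(n+2)$ for some $c>0$.
\end{description}
\end{theorem}

We call $\Q$ the {\it IIC measure}. The next theorem shows that the lifetime can be replaced by any other notion of size, and that the parameter may vary along the way.

\begin{definition}[Size property]\rm
A {\it size property} is a family $F$ of subsets of $\Lambda\times\T$ that is closed under taking supersets and under the translations $(x,t)\mapsto(yx,t+s)$, $y\in\Lambda$, $s\in\T$, and for which $\{\cC\in F\}$ is measurable.
\end{definition}

\begin{theorem}[Conditioning on size]\label{th2}
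Let $\P_j$ be the laws of the model along a sequence of parameters converging to the parameter of $\P$. Let $F_j$ be size properties with $\P_j(\cC\in F_j)>0$ and
\begin{equation}\label{rare}
\lim_{j\to\infty}\P_j(\cC\in F_j,\ \tau\le N)=0\quad\mbox{for every }N.
\end{equation}
Then $\P_j(\,\cdot\mid\cC\in F_j)\Rightarrow\Q$. In particular, $\P_j(\,\cdot\mid\tau=\infty)\Rightarrow\Q$ if the parameters tend to the critical value from the supercritical side.
\end{theorem}

The population at a given time is not invariant under time translations. Hence the measures of \cite{HHS02} need a further argument.

\begin{theorem}[Size-biasing]\label{th3}
Assume that the process dies out. Then for all $A\in\cP$ and $s\in\T$,
$$
\lim_{t\to\infty}\frac{m_{t+s}(A)}{m_t}=h(A),
$$
and $m_t^{-1}\E[\,|\xi_t|;\,\cdot\,]\Rightarrow\Q$ as $t\to\infty$.
\end{theorem}

A measure $\nu$ on the nonempty subsets $K$ of $\Lambda$ is {\it locally finite} if
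\begin{equation}\label{cap}
f(A):=\nu(K:K\cap A\ne\emptyset)<\infty\quad\mbox{for all }A\in\cP.
\end{equation}
A function $f$ of this form will be called a {\it capacity}. For capacities on $\Z^d$, homogeneity need not be assumed.

\begin{theorem}[Conditioning on a distant target]\label{th4}
Let $\Lambda=\Z^d$. Assume that $D$ is finite, that the model is invariant under $x\mapsto-x$, and that the process dies out.
\begin{description}
\item{(1)} Every harmonic capacity is a constant multiple of $h$.
\item{(2)} If $B_j\subset\Z^d$ are nonempty sets whose distance from $o$ tends to infinity, then
$$
\P(\,\cdot\mid\xi_t\cap B_j\ne\emptyset\mbox{ for some }t)\Rightarrow\Q.
$$
\end{description}
\end{theorem}

The same methods give some information on the limit.

\begin{theorem}[Structure of the IIC]\label{th5}
Assume that the process dies out.
\begin{description}
\item{(1)} $\Q$-a.s., for every integer $k$ there is an $n\ge k$ such that $\xi^x_{k,n}\in\{\emptyset,\xi_n\}$ for all $x\in\xi_k$.
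\item{(2)} If $\Lambda=\Z^d$, then the tail $\sigma$-field of $(\xi_n)_{n=0,1,\dots}$ is trivial under $\Q$.
\end{description}
\end{theorem}

Finally we turn to Swart's problem. In model (C), let $\xi^\dagger$ be the dual contact process, with rates $a(v^{-1})$. It has the same growth bound \cite[Theorem 1.2]{Swart09}. An {\it eigenmeasure of $\xi^\dagger$ with eigenvalue zero} is a nonzero locally finite measure $\nu$ such that $\int\nu(\mathrm{d}K)\P(\xi^{\dagger K}_t\in\cdot)=\nu$ for all $t$. Here and below, all measures are restricted to nonempty sets. An eigenmeasure is {\it homogeneous} if it is translation invariant.

\begin{corollary}[The critical eigenmeasure]\label{cor}
Up to a constant, $\xi^\dagger$ has exactly one homogeneous eigenmeasure $\nu$ with eigenvalue zero. Normalize it by $\nu(K:o\in K)=1$. Then
$$
\pi_t^{-1}\,\P(\xi^{\dagger\Lambda}_t\in\cdot)\to\nu\quad\mbox{vaguely as }t\to\infty.
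$$
If $\xi$ dies out, then also
$$
m_t^{-1}\sum_{x\in\Lambda}\P(\xi^{\dagger x}_t\in\cdot)\to\nu\quad\mbox{vaguely as }t\to\infty.
$$
Under the hypotheses of Theorem \ref{th4}, uniqueness holds without assuming homogeneity.
\end{corollary}

\begin{remark}[What is not covered]\rm
We do not treat Swart's problem for $\lambda_\infty>0$, nor its convergence part for surviving processes with $\lambda_\infty=0$. We do not treat conditioning on $\{x\in\xi_t\}$ for a fixed site $x$. The proofs use the Markov property in time, and they do not apply to unoriented percolation.
\end{remark}

\subsection{Outline}

Section 2 contains examples. Theorems \ref{th1} and \ref{th2} are proved in Section 3. There we follow the descendants of a single site, and whenever they die we pick another site that is still infected. Such restarts are a standard tool for supercritical processes \cite{Durrett}. We show that at criticality the expected number of restarts is a harmonic function, and that it lies below every increasing homogeneous harmonic function with the same normalization.

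In Section 4 we show that a harmonic function dominated by a harmonic capacity is itself a capacity. This allows us to use the extreme point argument of Choquet and Deny \cite{CD} and of Doob, Snell and Williamson \cite{DSW}, which gives the remaining results. Elementary facts on capacities are collected in the Appendix.

\section{Examples}

\subsection{The contact process on $\Z^d$}

\begin{example}[Equivalent constructions]\rm
Consider the critical nearest neighbour contact process on $\Z^d$, $d\ge1$. By Remark \ref{r:crit}, all our results apply. Write $|\cC|=\int_0^\infty|\xi_t|\,\mathrm{d}t$. The events
$$
\{\tau>j\},\quad\{|\cC|>j\},\quad\Big\{\sup_t|\xi_t|>j\Big\},\quad\Big\{\mathrm{diam}\bigcup_t\xi_t>j\Big\}
$$
come from size properties that satisfy \eqref{rare}. Conditioning on any of them gives $\Q$ in the limit. By Theorem \ref{th4}, so does conditioning the infection to leave a ball of radius $j$, or to reach a site $x_j$ with $|x_j|\to\infty$. In particular, both of Kesten's constructions exist and agree.
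\end{example}

\begin{example}[Approach from the subcritical side]\rm
In the same model let $\delta_j\downarrow\delta_c$. Then $\E_j|\cC|<\infty$ by \cite{AJ}, and $\E_j|\cC|\to\infty$ by monotone convergence, since $m_t\ge1$ at $\delta_c$. The ratio $\E_j[\,|\cC|;E]/\E_j|\cC|$ is an average of $\P_j(E\mid|\cC|>u)$ with weights proportional to $\P_j(|\cC|>u)\,\mathrm{d}u$. The weight of any bounded range of $u$ tends to zero. For a local event $E$, Theorem \ref{th2} gives $\P_j(E\mid|\cC|>u)\to\Q(E)$ when $j$ and $u$ both tend to infinity, at arbitrary rates. Hence $\E_j[\,|\cC|;\,\cdot\,]/\E_j|\cC|\Rightarrow\Q$.
\end{example}

\subsection{Oriented percolation}

\begin{example}[The usual lattices]\rm
The choice $D=\{-L,\dots,L\}^d$ gives the spread-out model, now for all $L\ge1$ and $d\ge1$. Percolation on $\Z^{d+1}$ with bonds $z\to z+e_i$ is model (O) with $D=\{o,e_1,\dots,e_d\}$, if the sum of the coordinates is taken as time. The lattice with bonds $(x,n)\to(x\pm e_i,n+1)$ becomes model (O) on the even sublattice after the change of variables $(x,n)\mapsto(x-ne_1,n)$. In the last two cases $D$ is not symmetric, so Theorem \ref{th4} does not apply as stated.
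\end{example}

\begin{example}[Both conditions on $F_j$ are needed]\rm
Take $d=1$ and $D=\{-1,0,1\}$. The event $\{j\in\xi_j\}$ is increasing but not translation invariant. It forces $1\in\xi_1$. The event that $\tau>j$ and $|\xi_n|\le1$ for all $n$ is translation invariant but not increasing. It forces $|\xi_1|=1$. Neither conditioning converges to $\Q$, because $\Q(\xi_1=\{-1,0\})>0$.
\end{example}

\section{Proofs of Theorem \ref{th1} and Theorem \ref{th2}}

We first show that the Green potential diverges. The argument is the second moment method for the harmonic martingale, as in \cite{ERS}. For the contact process, the construction of the harmonic function and the use of its variance go back to Swart \cite{Swart09}.

\begin{lemma}\label{l:div}
For all $t\in\T$ we have $\pi_t\ge(1+\kappa t)^{-1}$, where $\kappa=2\delta$ in model {\rm(C)} and $\kappa=1$ in model {\rm(O)}. In particular, $S_n\ge c\log(n+2)$.
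\end{lemma}

\pf For $\epsilon>0$ let $G_\epsilon(A)=\int_\T e^{-\epsilon t}m_t(A)\,\mathrm{d}t$, where $\mathrm{d}t$ is counting measure in model (O). By Assumption \ref{ass}, $G_\epsilon$ is finite and $G_\epsilon(o)\to\infty$ as $\epsilon\downarrow0$. Moreover, $G_\epsilon(A)\le|A|G_\epsilon(o)$ and
$$
P_sG_\epsilon(A)=e^{\epsilon s}\Big(G_\epsilon(A)-\int_{[0,s)}e^{-\epsilon t}m_t(A)\,\mathrm{d}t\Big).
$$
Since $\cP$ is countable, $G_\epsilon/G_\epsilon(o)$ has a pointwise limit $f$ along some sequence $\epsilon\downarrow0$. By dominated convergence and Lemma \ref{l:cap}, $f$ is a homogeneous harmonic capacity with $f(o)=1$. By Lemma \ref{l:cap}(2), the differences $\nabla_xf(A)=f(A)-f(A\setminus x)$ satisfy
\begin{equation}\label{grad}
0\le\nabla_xf(A)\le1,\qquad\sum_{x}\nabla_xf(A)\le f(A).
\end{equation}
We claim that
\begin{equation}\label{second}
\E f(\xi_t)^2\le1+\kappa t.
\end{equation}

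In model (C), let $\cL$ be the generator and $c(A,B)$ the jump rates. By \cite[Proposition 2.1]{Swart09}, $u(\xi^A_t)-\int_0^t\cL u(\xi^A_s)\,\mathrm{d}s$ is a martingale for every function $u$ of polynomial growth in $|A|$. Since $f(\xi_t^A)$ is a martingale, $\int_0^t\cL f(\xi^A_s)\,\mathrm{d}s$ is a continuous martingale of finite variation, and so $\cL f=0$. Thus the upward and downward drifts of $f$ are equal. By \eqref{grad},
\begin{align*}
\cL(f^2)(A)&=\sum_Bc(A,B)\big(f(B)-f(A)\big)^2\le\sum_Bc(A,B)\,|f(B)-f(A)|\\
&=2\delta\sum_{x}\nabla_xf(A)\le2\delta f(A).
\end{align*}
As $\E f(\xi_s)=1$, this gives \eqref{second}.

In model (O), the events $\{y\in\xi^A_1\}$, $y\in\Z^d$, are independent. The Efron--Stein inequality and \eqref{grad} give
$$
\mathrm{Var}\,f(\xi^A_1)\le\E\sum_y\big(\nabla_yf(\xi^A_1)\big)^2\le\E f(\xi^A_1)=f(A),
$$
and \eqref{second} follows by induction on $t$.

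Finally, by the Cauchy--Schwarz inequality, $1=(\E f(\xi_t))^2\le\pi_t\,\E f(\xi_t)^2$. \qed

We now define the {\it restart procedure}. It runs at integer times in both models. Fix $A\in\cP$. We construct sets $\zeta_n\subset\xi^A_n$ recursively. Put $\zeta_0^-=\emptyset$ and $\zeta_n^-=\xi^{\zeta_{n-1}}_{n-1,n}$ for $n\ge1$, and let
$$
R_n=\{\zeta_n^-=\emptyset,\ \xi^A_n\ne\emptyset\}.
$$
On $R_n$ we {\it restart}: we choose $X_n$ uniformly from $\xi^A_n$ and put $\zeta_n=\{X_n\}$. Off $R_n$ we put $\zeta_n=\zeta_n^-$. The uniform choices use auxiliary independent random variables. Let $\cG_n$ be generated by $\cF_n$ and the auxiliary variables up to time $n$. The marks after time $n$ are independent of $\cG_n$.

Define
\begin{equation}\label{def-h}
u_n(A)=\P(R_n),\qquad h_n(A)=\sum_{i=0}^nu_i(A),\qquad h(A)=\sum_{i=0}^\infty u_i(A).
\end{equation}
Thus $h(A)$ is the expected number of restarts, including the one at time $0$. Clearly $h$ is homogeneous, $h(\emptyset)=0$ and $h(o)=1$.

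\begin{lemma}\label{l:restart}
(1) For all $A\in\cP$ and $n\ge0$,
\begin{equation}\label{renewal}
\pi_n(A)=\sum_{i=0}^nu_i(A)\,\pi_{n-i}.
\end{equation}

(2) If $f$ is increasing and $P_1f=f$, then
\begin{equation}\label{minor}
f(A)\ge\sum_{n=0}^\infty\E[f(X_n);R_n].
\end{equation}
\end{lemma}

\pf (1) By construction, $\xi^A_n\ne\emptyset$ if and only if $\zeta_n\ne\emptyset$. Split this event according to the time $i\le n$ of the last restart. It is the disjoint union of the events $R_i\cap\{\xi^{X_i}_{i,n}\ne\emptyset\}$. Conditioning on $\cG_i$ shows that the $i$-th of them has probability $u_i(A)\pi_{n-i}$.

(2) Since $f(\emptyset)=0$, we have $f(\zeta_n)=f(\zeta_n^-)+f(X_n)\mathbf 1_{R_n}$. For $n\ge1$, $\E[f(\zeta_n^-)\mid\cG_{n-1}]=f(\zeta_{n-1})$. Therefore
$$
\sum_{i=0}^n\E[f(X_i);R_i]=\E f(\zeta_n)\le\E f(\xi^A_n)=f(A).
$$
Let $n\to\infty$. \qed

Put $S_n(A)=\sum_{j=0}^n\pi_j(A)$. Since $\pi_n$ is nonincreasing, \eqref{renewal} gives
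\begin{equation}\label{lower}
h_n(A)\le\frac{\pi_n(A)}{\pi_n}\le|A|.
\end{equation}
Summing \eqref{renewal} gives a bound in the opposite direction:
\begin{equation}\label{upper}
\frac{S_n(A)}{S_n}=\sum_{i=0}^nu_i(A)\frac{S_{n-i}}{S_n}\le h_n(A).
\end{equation}

\begin{proposition}\label{p:unique}
The function $h$ is increasing and $P_1h=h$. If $f$ is increasing and homogeneous and $P_1f=f$, then $f=f(o)h$.
\end{proposition}

\pf By \eqref{lower}, $h(A)\le|A|$. By Lemma \ref{l:div}, $S_n\to\infty$, and so $S_{n-i}/S_n\to1$ for each $i$. Dominated convergence in \eqref{upper} yields
$$
h(A)=\lim_{n\to\infty}\frac{S_n(A)}{S_n}.
$$
In particular, $h$ is increasing. By the Markov property,
$$
|\E S_n(\xi^A_1)-S_n(A)|=|\pi_{n+1}(A)-\pi_0(A)|\le1.
$$
Divide by $S_n$ and let $n\to\infty$. Since $S_n(B)/S_n\le|B|$, dominated convergence gives $P_1h=h$.

Let $f$ be as in the statement. By \eqref{minor}, the function $w=f-f(o)h$ is nonnegative. It is homogeneous, and $\E w(\xi_n)=w(o)=0$ for every $n$. By \eqref{irr}, $w=0$. \qed

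\subsection{Proof of Theorem \ref{th1}}

(1) Let $f$ be a pointwise limit of $\pi_n(\cdot)/\pi_n$ along a subsequence. It is homogeneous, and $f\ge h$ by \eqref{lower}. By Fatou's lemma, for every integer $k$,
$$
\E f(\xi_k)\le\limsup_{n\to\infty}\frac{\pi_{n+k}}{\pi_n}\le1=\E h(\xi_k).
$$
By \eqref{irr}, $f=h$. Hence $\pi_n(A)/\pi_n\to h(A)$ for all $A$. By dominated convergence, $\pi_{n+1}/\pi_n\to\E h(\xi_1)=1$. Since $\pi_t(A)$ is monotone in $t$, these two limits imply \eqref{ratio}.

Now divide the identity $\E\pi_t(\xi^A_s)=\pi_{t+s}(A)$ by $\pi_t$ and let $t\to\infty$. This gives $P_sh=h$ for all $s\in\T$. Uniqueness is contained in Proposition \ref{p:unique}.

(2) The process $h(\xi_t)$ is a nonnegative martingale with mean one, so $\Q$ exists by Kolmogorov's extension theorem. Let $t\ge k+n$. Assume first that $t$ is an integer. For $E\in\cF_k$, \eqref{lower} gives
$$
\P(E,\ \xi_t\ne\emptyset)=\E[\pi_{t-k}(\xi_k);E]\ge\pi_{t-k}\,\E[h_n(\xi_k);E]\ge\pi_t\,\E[h_n(\xi_k);E].
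$$
The same holds for real $t$. Indeed, for real $s\ge n$ the events $R_i\cap\{\xi^{X_i}_{i,s}\ne\emptyset\}$, $i\le n$, are still disjoint, and so $\pi_s(A)\ge h_n(A)\pi_s$.

Thus, on $\cF_k$, both $\P(\,\cdot\mid\xi_t\ne\emptyset)$ and $\Q$ dominate the measure $\E[h_n(\xi_k);\,\cdot\,]$. By \eqref{upper}, the total mass of this measure is at least
$$
\frac{\E S_n(\xi_k)}{S_n}=\frac1{S_n}\sum_{j=k}^{k+n}\pi_j\ge1-\frac{S_k}{S_n}.
$$
This proves \eqref{rate}. The lower bound on $S_n$ is in Lemma \ref{l:div}. \qed

\subsection{Proof of Theorem \ref{th2}}

Fix a local event $E$ and integers $k<N$ with $E\in\cF_k$. Put
$$
\rho_j=\P_j(\cC\in F_j),\qquad\epsilon_j=\P_j(\cC\in F_j,\ \tau\le N).
$$
Run the restart procedure from the set $\xi_k$ at time $k$, and index $R_n$ and $X_n$ by the actual time $n\ge k$. On $R_n$, the cluster of $(X_n,n)$ is a subset of $\cC$. It is the translate by $(X_n,n)$ of a set $\cC_n$ which, given $\cG_n$, has the law of $\cC$. Let
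$$
V_n=R_n\cap\{\cC_n\in F_j\}.
$$
Since $F_j$ is a size property, $V_n\subset\{\cC\in F_j\}$.

If $i<n\le N$, then on $R_i\cap R_n$ the cluster of $(X_i,i)$ has died by time $n$. Hence $V_i\cap R_n\in\cG_n$ and $\P_j(V_i\cap R_n)\le\epsilon_j$. Splitting according to the first $n$ for which $V_n$ occurs, we get
\begin{align*}
\P_j(E,\ \cC\in F_j)&\ge\sum_{n=k}^N\P_j\Big((E\cap V_n)\setminus\bigcup_{k\le i<n}V_i\Big)\\
&=\rho_j\sum_{n=k}^N\P_j\Big((E\cap R_n)\setminus\bigcup_{k\le i<n}V_i\Big)\\
&\ge\rho_j\Big(\sum_{n=k}^N\P_j(E\cap R_n)-N^2\epsilon_j\Big).
\end{align*}

For $B\in\cP$, the event $E\cap R_n\cap\{\xi_t\subset B\mbox{ for all }t\le N\}$ depends only on the auxiliary variables and on the marks of finitely many sites up to time $N$. The law of these marks under $\P_j$ converges in total variation to their law under $\P$. Almost surely, only finitely many sites are infected by time $N$. Letting $B\uparrow\Lambda$, we obtain $\liminf_j\P_j(E\cap R_n)\ge\P(E\cap R_n)$. By \eqref{rare},
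$$
\liminf_{j\to\infty}\P_j(E\mid\cC\in F_j)\ge\sum_{n=k}^N\P(E\cap R_n)=\E[h_{N-k}(\xi_k);E].
$$
As $N\to\infty$, the right hand side increases to $\Q(E)$. The same bound holds for the complement of $E$. Since $\Q$ is a probability measure, $\P_j(E\mid\cC\in F_j)\to\Q(E)$.

For the last assertion, let $F_j$ be the family of sets that are unbounded in time. Then the probability in \eqref{rare} is zero. \qed

\section{Proofs of Theorems \ref{th3}, \ref{th4} and \ref{th5}}

\subsection{Preparation for the proofs}

We start with a standard coupling.

\begin{lemma}\label{l:couple}
Let $y\in A\in\cP$. One can construct $(\xi^y,\xi^A)$ together with a process $\widetilde\xi^A$, independent of $\xi^y$ and distributed as $\xi^A$, such that $\xi^A_t\setminus\xi^y_t\subset\widetilde\xi^A_t$ for all $t$.
\end{lemma}

\pf Take two independent families of marks, $\omega$ and $\widetilde\omega$. Define $\xi^y$ from $\omega$ and $\widetilde\xi^A$ from $\widetilde\omega$. Form a third family $\omega^*$ as follows. In model (C), the marks of a site $x$ at time $t$ are those of $\omega$ if $x\in\xi^y_{t-}$, and those of $\widetilde\omega$ otherwise. In model (O), the bonds leaving $(x,n)$ are those of $\omega$ if $x\in\xi^y_n$, and those of $\widetilde\omega$ otherwise. The choice depends only on the past. By the Markov property, applied at the successive jump times of $\xi^y$, the family $\omega^*$ has the same law as $\omega$.

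The process started from $y$ in $\omega^*$ is $\xi^y$. Define $\xi^A$ from $\omega^*$. An open path of $\omega^*$ that ends outside $\xi^y_t$ at time $t$ never meets the cluster of $y$. It is therefore open in $\widetilde\omega$. \qed

A sequence $H=(H_n)_{n\ge0}$ of functions on $\cP$ is {\it space-time harmonic} if $H_n=P_1H_{n+1}$ for all $n$. Let $\cK$ be the convex cone of space-time harmonic sequences for which every $H_n$ is a capacity. We identify a function with the corresponding constant sequence. By \eqref{ratio} and Lemma \ref{l:cap}, $h\in\cK$.

For $v\in D$ put $q_v=\P(v\in\xi_1)>0$. Lemma \ref{l:cap}(3) gives the Harnack inequality
\begin{equation}\label{harnack}
H_n(A)\ge q_v\,H_{n+1}(Av),\qquad H\in\cK,\ v\in D.
\end{equation}
The constant does not depend on $A$. This is the reason for working with capacities.

For $A\in\cP$ let
$$
W_n(A)=\{\emptyset\ne\xi^y_n\ne\xi^A_n\mbox{ for some }y\in A\}.
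$$

\begin{lemma}\label{l:face}
Let $H\in\cK$.

(1) For all $A\in\cP$ and $n\ge0$,
$$
\E[H_n(\xi^A_n);W_n(A)]\le2|A|\,\pi_n(A)\,H_0(A).
$$

(2) Assume that the process dies out. If $H'$ is space-time harmonic and $0\le H'\le H$, then $H'\in\cK$.
\end{lemma}

\pf (1) Fix $y\in A$ and use Lemma \ref{l:couple}. Capacities are increasing and subadditive, so $H_n(\xi^A_n)\le H_n(\xi^y_n)+H_n(\widetilde\xi^A_n)$. If $\emptyset\ne\xi^y_n\ne\xi^A_n$, then both $\xi^y_n$ and $\widetilde\xi^A_n$ are nonempty. By independence,
$$
\E[H_n(\xi^A_n);\ \emptyset\ne\xi^y_n\ne\xi^A_n]\le H_0(y)\pi_n(A)+\pi_nH_0(A)\le2\pi_n(A)H_0(A).
$$
Now sum over $y\in A$.

(2) Let $B\subset A$. Off $W_n(A)$, the set $\xi^B_n$ is either empty or equal to $\xi^A_n$. Therefore
$$
\big|H'_n(\xi^B_n)-H'_n(\xi^A_n)\mathbf 1_{\{\xi^B_n\ne\emptyset\}}\big|\le H_n(\xi^A_n)\mathbf 1_{W_n(A)}.
$$
Take expectations. Since $\pi_n(A)\to0$, part (1) shows that for all $B\in\cP$,
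$$
H'_0(B\cap A)=\lim_{n\to\infty}\E[H'_n(\xi^A_n);\ B\cap K_n\ne\emptyset],
$$
where $K_n=\{y\in A:\xi^y_n\ne\emptyset\}$. For each $n$, the expectation is a capacity as a function of $B$. By Lemma \ref{l:cap}(1), $B\mapsto H'_0(B\cap A)$ is a capacity. Letting $A\uparrow\Lambda$, we see that $H'_0$ is a capacity. The same argument applied to the shifted sequences shows that every $H'_k$ is a capacity. \qed

\subsection{Proof of Theorem \ref{th3}}

Let $\cK_1$ be the set of $H\in\cK$ such that every $H_n$ is homogeneous and $H_0(o)=1$. We first prove that
\begin{equation}\label{K1}
\cK_1=\{h\}.
\end{equation}
For homogeneous $H\in\cK$, subadditivity and \eqref{harnack} give
\begin{equation}\label{bound}
H_n(A)\le|A|\,q_o^{-n}H_0(o).
\end{equation}
By Lemma \ref{l:cap}(1) and dominated convergence, the convex set $\cK_1$ is therefore compact for pointwise convergence.

Let $H$ be an extreme point of $\cK_1$, and put $H'_n=q_oH_{n+1}$. Then $H'\in\cK$, and $H'\le H$ by \eqref{harnack}. By Lemma \ref{l:face}(2), $H-H'\in\cK$. By \eqref{bound}, each of $H'$ and $H-H'$ is either zero or a positive multiple of an element of $\cK_1$. Extremality shows that $H'$ is a multiple of $H$. Thus $H_n=z^nf$ for some $z\ge0$ and some homogeneous capacity $f$ with $f(o)=1$.

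We have $1=z^n\E f(\xi_n)$ and $\pi_n\le\E f(\xi_n)\le m_n$. Both bounds are $e^{o(n)}$, by Lemma \ref{l:div} and Assumption \ref{ass}. Hence $z=1$, and Proposition \ref{p:unique} gives $f=h$. The Krein--Milman theorem now yields \eqref{K1}.

Let $t_j\to\infty$, and put
$$
H^{(j)}_n(A)=\frac{m_{t_j-n}(A)}{m_{t_j}},\qquad n\le t_j.
$$
These are homogeneous capacities, and $H^{(j)}_n=P_1H^{(j)}_{n+1}$ when $n+1\le t_j$. Since $m_{t+1}\ge q_om_t$, we have $H^{(j)}_n(A)\le|A|q_o^{-n}$. Thus every subsequential limit lies in $\cK_1$. By \eqref{K1},
$$
\lim_{t\to\infty}\frac{m_{t-n}(A)}{m_t}=h(A)\quad\mbox{for all integers }n\ge0.
$$
By dominated convergence,
$$
\frac{m_{t+s}(A)}{m_t}=\frac{\E m_t(\xi^A_s)}{m_t}\to P_sh(A)=h(A).
$$
In the same way, for an integer $k$ and $E\in\cF_k$,
$$
\frac{\E[\,|\xi_t|;E]}{m_t}=\frac{\E[m_{t-k}(\xi_k);E]}{m_t}\to\E[h(\xi_k);E]=\Q(E).
$$
\qed

\subsection{Proof of Theorem \ref{th4}}

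Let $\|x\|$ be the word length of $x$ with respect to the symmetric generating set $D$, and let $M=\max_{v\in D}q_v^{-1}$. In model (C), the expected number of chains of $r$ successive arrows that start at a given site and are completed by time $k$ equals $(k\sum_va(v))^r/r!$. Consequently, in both models, for all $A\in\cP$, $k\ge0$ and $b>1$,
\begin{equation}\label{speed}
\lim_{r\to\infty}b^r\,\P\big(\xi^A_t\mbox{ contains some $x$ with $\|x\|\ge r$, for some }t\le k\big)=0.
\end{equation}
In particular, the function $\Phi(B)=\sum_{x\in B}M^{\|x\|}$ satisfies $P_k\Phi<\infty$.

If $f$ is a capacity with $P_1f\le f$, then Lemma \ref{l:cap}(3) gives $q_vf(A+v)\le f(A)$ for $v\in D$. Hence
\begin{equation}\label{exp}
f(A)\le f(o)\,\Phi(A).
\end{equation}

(1) Let $\cK_2$ be the convex set of capacities $f$ with $P_1f=f$ and $f(o)=1$. By \eqref{exp}, it is compact, and it suffices to prove that $\cK_2=\{h\}$.

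Let $f$ be an extreme point of $\cK_2$ and let $v\in D$. The function $f'(A)=q_vf(A+v)$ belongs to $\cK$, and $f'\le f$. By Lemma \ref{l:face}(2), $f-f'\in\cK$. As in the previous proof, $f'$ is a multiple of $f$. Since $D$ generates $\Z^d$, it follows that
$$
f(A+x)=f(x)f(A),\qquad x\in\Z^d,\ A\in\cP.
$$
In particular, $f(x)f(-x)=1$.

Run the restart procedure from the random set $\xi_1$, and let $\mu(x)$ be the expected number of restarts at the site $x$. The total mass of $\mu$ is $\E h(\xi_1)=1$. The measure $\mu$ is symmetric, because the model is symmetric and the sites $X_n$ are chosen uniformly. Also, $\mu(v)\ge\P(\xi_1=\{v\})>0$ for $v\in D$. By \eqref{minor},
$$
1=\E f(\xi_1)\ge\sum_x\mu(x)f(x)=\sum_x\mu(x)\,\frac{f(x)+f(x)^{-1}}2.
$$
This forces $f(v)=1$ for all $v\in D$. Thus $f$ is homogeneous, and $f=h$ by Proposition \ref{p:unique}. By the Krein--Milman theorem, $\cK_2=\{h\}$.

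(2) Let $\varphi_j(A)$ be the probability that $\xi^A_t\cap B_j\ne\emptyset$ for some $t$, and let $r_j=\min_{x\in B_j}\|x\|$. The function $\varphi_j$ is a capacity with $P_1\varphi_j\le\varphi_j$. Since $\varphi_j(x)=1$ for $x\in B_j$, \eqref{exp} gives $\varphi_j(o)\ge M^{-r_j}$. By \eqref{speed}, for fixed $A$ and $k$,
\begin{equation}\label{early}
\P(\xi^A_t\cap B_j\ne\emptyset\mbox{ for some }t\le k)\big/\varphi_j(o)\to0.
\end{equation}
For $k=1$, the probability in \eqref{early} is an upper bound for $\varphi_j(A)-P_1\varphi_j(A)$. Together with \eqref{exp}, this shows that every subsequential limit of $\varphi_j/\varphi_j(o)$ belongs to $\cK_2$. Hence $\varphi_j/\varphi_j(o)\to h$.

Let $E\in\cF_k$. By \eqref{early} and the Markov property, the conditional probability of $E$ in the statement differs from $\E[\varphi_j(\xi_k);E]/\varphi_j(o)$ by a term that tends to zero. By \eqref{exp} and dominated convergence, it converges to $\Q(E)$. \qed

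\subsection{Proof of Theorem \ref{th5}}

(1) Put $\psi_n(A)=\E[h(\xi^A_n);W_n(A)]$. Then $\psi_n\le h$, and $\psi_n\to0$ pointwise by Lemma \ref{l:face}(1). Therefore
$$
\Q\big(\xi^x_{k,k+n}\notin\{\emptyset,\xi_{k+n}\}\mbox{ for some }x\in\xi_k\big)=\E\psi_n(\xi_k)\to0.
$$

(2) Under $\Q$, $(\xi_n)$ is a Markov chain on the nonempty finite sets, with transition probabilities $\P(\xi^A_1=B)h(B)/h(A)$. Let $E$ be a tail event, and let $\phi_n(A)$ be its probability for this chain started from $A$ at time $n$. The sequences $(h\phi_n)$ and $(h(1-\phi_n))$ are space-time harmonic and bounded by $h$. By Lemma \ref{l:face}(2), both belong to $\cK$.

Fix $v\in D$ and put $\phi'_n(A)=\phi_{n+1}(A+v)$. Since $h$ is homogeneous, \eqref{harnack} gives
$$
q_v\phi'_n\le\phi_n,\qquad q_v(1-\phi'_n)\le1-\phi_n.
$$
From every starting point, $\phi_n(\xi_n)$ and $\phi'_n(\xi_n)$ are bounded martingales for the chain. The first converges to $\mathbf 1_E$. By the two inequalities, so does the second. Hence $\phi'=\phi$.

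Taking $v=o$ shows that $\phi_n$ does not depend on $n$. The other $v\in D$ then show that it is homogeneous. By Proposition \ref{p:unique}, $h\phi_0$ is a multiple of $h$. Thus $\phi_0$ is constant, and $\Q(E)\in\{0,1\}$. \qed

\subsection{Proof of Corollary \ref{cor}}

Reversing time in the graphical construction gives the duality relation
$$
\P(\xi^{\dagger K}_t\cap A\ne\emptyset)=\P(K\cap\xi^A_t\ne\emptyset).
$$
Thus, if $\nu$ has capacity $f$, then $\int\nu(\mathrm{d}K)\P(\xi^{\dagger K}_t\in\cdot)$ has capacity $P_tf$. By Lemma \ref{l:cap}(1), eigenmeasures with eigenvalue zero correspond exactly to nonzero harmonic capacities, and homogeneous ones to homogeneous capacities. Since $h$ is a capacity, the statements on existence and uniqueness follow from Theorem \ref{th1}(1) and Theorem \ref{th4}(1).

By duality again, the measures $\P(\xi^{\dagger\Lambda}_t\in\cdot)$ and $\sum_x\P(\xi^{\dagger x}_t\in\cdot)$ have capacities $\pi_t(\cdot)$ and $m_t(\cdot)$. The two limits follow from \eqref{ratio}, Theorem \ref{th3} and Lemma \ref{l:cap}(1). \qed

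\section{Appendix: Review on capacities}

Give the set of nonempty subsets of $\Lambda$ the product topology. For $A\in\cP$, the set $[A]=\{K:K\cap A\ne\emptyset\}$ is compact and open, and every compact set lies in some $[A]$. The following facts are standard.

\begin{lemma}\label{l:cap}
(1) A capacity determines its measure in \eqref{cap}. If capacities $f_j$ converge pointwise to a finite function $f$, then $f$ is a capacity, and the corresponding measures converge vaguely.

(2) A capacity $f$ is increasing and subadditive, and
$$
\sum_{x\in A}\big(f(A)-f(A\setminus x)\big)\le f(A).
$$

(3) If $f$ is a capacity, then $P_1f(A)\ge\P(v\in\xi_1)\,f(Av)$ for all $v\in\Lambda$.

(4) The functions $\pi_t(\cdot)$, $m_t(\cdot)$ and $A\mapsto\P(\xi^A_t\cap B\ne\emptyset\mbox{ for some }t)$ are capacities. So are sums and integrals of capacities with nonnegative weights, whenever they are finite.
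\end{lemma}

\pf (1) For $B\subset A$ we have $\nu(K:\emptyset\ne K\cap A\subset B)=f(A)-f(A\setminus B)$. By inclusion--exclusion, the measure of each cylinder $\{K:K\cap A=B\}$ with $B\ne\emptyset$ is a finite linear combination of values of $f$. These cylinders determine $\nu$.

If $f_j\to f$, then $\nu_j([A])$ is bounded in $j$ for each $A$, so the sequence $\nu_j$ is vaguely relatively compact. Since $[A]$ is compact and open, every limit point has capacity $f$. There is only one such measure.

(2) The first two properties are clear from \eqref{cap}. The sum equals $\nu(K:|K\cap A|=1)$.

(3) If $K$ meets $Av$, choose $x\in A$ with $xv\in K$. Then
$$
\P(\xi^A_1\cap K\ne\emptyset)\ge\P(xv\in\xi^x_1)=\P(v\in\xi_1).
$$
Integrate with respect to $\nu$.

(4) Fix a target set in space-time, and let $K$ be the random set of sites $x$ such that an open path leads from $(x,0)$ to the target. The process started from $A$ hits the target with probability $\P(K\cap A\ne\emptyset)$, and this is a capacity. Sums and integrals of capacities correspond to sums and integrals of measures. In particular, $m_t(A)=\sum_y\P(y\in\xi^A_t)$ is a capacity. \qed

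\end{document}
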